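\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{{\mathbf C}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Proof}{\par\noindent{\bf Proof.} }
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}

\title{\bf Abelian-by-free subgroups of arrangement groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section*{0. Introduction.}

By an arrangement group we mean the fundamental group of the complement to finitely many lines in the complex projective plane. The method of Zariski and van Kampen presents such a group by commutator relations, but says little about its subgroups. The arrangement groups which are well understood resemble pure braid groups. Those of fiber type are residually torsion-free nilpotent ([FR1]), a number of others embed in products of free groups ([CFR]), and the groups of graphic arrangements were recently shown to be torsion-free and residually finite ([G]). Solvable subgroups of braid groups are finitely generated and virtually abelian ([BLM]). For general arrangements, even the questions of torsion ([FR2], Problem 2.3) and of residual finiteness and linearity ([E], Question 3.1) are recorded as open (cf.\ also [G]). For smooth projective varieties, residual finiteness was disproved by Toledo ([T]).

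We consider the problem of deciding which groups can be subgroups of an arrangement group, and solve it for finitely generated extensions of free groups by abelian normal subgroups. The only restriction turns out to be the one which appears in Higman's description of the subgroups of arbitrary finitely presented groups ([H]).

\medskip\noindent{\bf Main Theorem.} {\it There is an arrangement $\mathcal A$ of lines in $\PP^2$, each defined over $\Q$, with the following properties.

a) A finitely generated abelian-by-free group embeds in $\pi_1(\PP^2-\mathcal A)$ if and only if it is recursively presented.

b) For every countable abelian group $A$ and every action of $\Z$ on $A$, the group $A\rtimes\Z$ embeds in $\pi_1(\PP^2-\mathcal A)$.}

\medskip
Thus a single arrangement group contains all the Baumslag--Solitar groups $BS(1,n)$, all groups $\Z^n\rtimes\Z$, all lamplighter groups, and the groups $\Q$ and $\Q/\Z$. In particular the questions quoted above have negative answers (cf.\ 5.2).

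The proof has three ingredients. The first is a theorem on braid monodromy: if some lines of an arrangement are nearly horizontal, then their crossings with the other lines produce all the braids which one could expect (sect.\ 1). The commutation arguments there go back to Nori ([N]) and to Oka and Sakamoto ([OS]). The second is a construction of collections of lines, called layers, which test whether a braid comes from a given linear subspace (sect.\ 2). Combining layers, we obtain an arrangement in which the relation at one node creates a prescribed quotient of a sum of permutation modules (sect.\ 3). The third is an encoding of any finitely presented module over a product of two free groups in such a quotient (sect.\ 4). As in Mihailova's work ([Mi]), two free factors are enough to carry arbitrary relations. Belyaev's embedding theorem for rings ([B]) then completes the proof (sect.\ 5).

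We make no attempt to estimate the number of lines. Our method does not decide whether every finitely presented group embeds in an arrangement group.

\section{Preliminaries}

\subsection{Setting.}
An {\it arrangement complement} is a complex affine space with finitely many hyperplanes removed. {\it Rational} means defined over $\Q$. By Zariski's theorem ([Z]), the inclusion of a generic line section of an arrangement complement is surjective on $\pi_1$, and that of a generic plane section is bijective. So the fundamental group of a rational arrangement complement is the group of a rational line arrangement. This class of groups contains the finitely generated free groups and is closed under direct products.

A {\it configuration space} is a finite product of spaces $\Conf_n$ of $n$ distinct ordered points in $\C$. The coordinates of one factor form a {\it block}. We put $P_n=\pi_1(\Conf_n)$. Forgetting a point is a fibration of aspherical spaces, so the fundamental group of its fiber injects ([FN]).

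\subsection{Paths in a moving punctured plane.}
Let $Q_n=\{(p,q,S)\in\C^2\times\Conf_n \mid p,q\notin S\}$, where $p=q$ is allowed. This is the fiber square of $\Conf_{n+1}\to\Conf_n$. Hence it is aspherical and $\pi_1(Q_n)=P_{n+1}\times_{P_n}P_{n+1}$. This group acts on the homotopy classes of paths from $p$ to $q$ in $\C-S$.

\begin{lem}\label{path}
A path $\alpha$ from $p$ to $q$ identifies the two factors $P_{n+1}$, and the stabilizer of the class of $\alpha$ is the diagonal.
\end{lem}
\Proof Moving $q$ along $\alpha$, we can assume that $\alpha$ is constant. The diagonal is the image of the fundamental group of $\{p=q\}$ and therefore fixes $\alpha$. It is a complement to the normal subgroup $\pi_1(\C-S,p)\times1$, which acts simply transitively.

\subsection{Braid monodromy.}
Let $S$ be a finite set of non-vertical lines in the plane with coordinates $(u,h)$. We regard them as graphs of affine functions of $u$. Let $V(S)$ be the set of abscissas of their intersection points. For a finite set $V\subset\C$ put $\Phi(V)=\pi_1(\C-V,u_0)$, where $u_0$ is a large positive number. Let $\Pi(S)$ be the fundamental group of the fiber $\C-S(u_0)$, based near infinity. The braid monodromy maps $\Phi(V(S))$ to the pure braid group of $S(u_0)$, which acts on $\Pi(S)$. We compose loops so that this is a left action. For $T\subset S$ let $R_T\subset\Pi(S)$ be the normal closure of the meridians of $T$.

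We shall use the theorem of Zariski and van Kampen ([vK]) in the following form. Let $V_0\subset V(S)$ be non-empty, and let $\Gamma$ be the group of the projective arrangement formed by $S$ and the vertical lines over $V_0$. Put
$$N=\Ker\bigl(\Gamma\to\pi_1(\PP^1-V_0)\bigr).\eqno(1.3.1)$$
Then $N$ is the quotient of $\Pi(S)$ by the smallest $\Phi(V(S))$-invariant normal subgroup containing the local relations of the intersection points of $S$ lying over $\PP^1-V_0$. Moreover each element of $\Phi(V(S))$ acts on $N$ as conjugation by an element of $\Gamma$. To see this, remove all the singular fibers, split the resulting fibration by a section near infinity which extends over $\PP^1-V_0$, and fill in the fibers over $\PP^1-V_0$. The same description holds for the affine arrangement, with $\C$ in place of $\PP^1$.

Let $A,T\subset S$ be disjoint. Denote by $V(A,T)$ the set of abscissas at which a line of $A$ meets a line of $T$. We call the pair $(A,T)$ {\it generic} if each of these abscissas comes from only one pair of lines of $S$. Let $\Phi(A,T)\subset\Phi(V(S))$ be the normal closure of the small loops around $V(A,T)$. Let $\KK(A,T)$ be the group of pure braids which become trivial when $A$ is deleted and also when $T$ is deleted. For a generic pair, the monodromy maps $\Phi(A,T)$ into $\KK(A,T)$.

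\begin{lem}\label{horizontal}
Suppose that the lines of $A$ are horizontal, those of $T$ are not, and $(A,S-A)$ is generic. Then $\Phi(A,T)\to\KK(A,T)$ is onto.
\end{lem}
\Proof We use induction on $|A|$. Let $a\in A$ and $S'=S-\{a\}$. An element of $\KK(A,T)$ which becomes trivial on deleting $a$ is obtained by moving $a$ along a loop in $R_T\subset\Pi(S')$. It is enough to produce these elements.

Let $Y$ be the complement in $\C^2$ to $S'$ and to the vertical lines over $V(S')$. Then $\pi_1(Y)=\Pi(S')\rtimes\Phi(V(S'))$, and $R_T$ is the normal closure in $\pi_1(Y)$ of the meridians of $T$. Let $H$ be the set of heights of the horizontal lines in $S'$. The fibers of $h:Y\to\C-H$ are smooth, connected and non-empty. The line $a$ contains no multiple point of the arrangement defining $Y$, so $a\cap Y$ is a generic fiber. By Lemma 1.5 of [N] the sequence
$$\pi_1(a\cap Y)\to\pi_1(Y)\to\pi_1(\C-H)\to1\eqno(1.3.2)$$
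is exact. For $s\in T$, the centralizer of a meridian of $s$ maps onto $\pi_1(\C-H)$, as one sees from loops running alongside $s$. Hence all conjugates of this meridian are conjugates by the image of $\pi_1(a\cap Y)=\Phi(V(S))$. So $\Phi(\{a\},T)$ maps onto $R_T$. Finally, the braid monodromy of $S$ is induced by the restriction to $a$ of the map $(u,h)\mapsto(S'(u),h)$ defined on $Y$, and the lemma follows.

\begin{coro}\label{commute}
For any $S$ and disjoint $A,T\subset S$, the images of $R_A$ and $R_T$ commute in the largest quotient of $\Pi(S)$ on which $\KK(A,T)$ acts trivially.
\end{coro}
\Proof The assertion concerns only a punctured plane. So we may take for $T$ generic lines, and for $S-T$ generic horizontal lines. Let $Y$ be the complement in $\C^2$ to $S$ and the vertical lines over $V(S)-V(A,T)$. By Lemma \ref{horizontal}, the quotient in question is the image of $\Pi(S)$ in $\pi_1(Y)$. A line $a\in A$ meets the rest of this arrangement only in nodes. Hence a meridian of $a$ commutes with the image of the fundamental group of a nearby horizontal line. As in (1.3.2), this image is normal and contains the image of $R_T$.

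\subsection{Nearly horizontal lines.}
From now on $x$ and $y$ denote the lines $h=0$ and $h=1$.

\begin{prop}\label{slow}
Let $S'$ be a fixed set of non-horizontal lines. Let $A=A_\rho$ be a set of lines, each tending to a horizontal line as $\rho\to\infty$; the limits need not be distinct. Let $U$ be the set of abscissas at which $S'$ meets these limits. Assume that for all large $\rho$

a) the pair $(A,S')$ is generic in $S=A\cup S'\cup\{x,y\}$;

b) the set $V''=V(A\cup\{x,y\})$ avoids a fixed neighborhood of $U$.

\noindent Then for large $\rho$ and every $T\subset S'$ the map $\Phi(A,T)\to\KK(A,T)$ is onto.
\end{prop}
\Proof Put $V'=V(S'\cup\{x,y\})$. Choose closed discs $\Delta_i$ centered at the points of $U$. Take them so small that the discs of twice the radius are disjoint, avoid $V''$, and contain no point of $V'$ other than the center. Let $D$ be an open disc containing these larger discs and $V'$.

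We let $S'$ and $A$ move with independent times $u$ and $w$. For $s\in S'$ and $a\in A$, the equation $s(u)=a(w)$ defines a line $u=\lambda_{sa}(w)$. The affine function $\lambda_{sa}$ tends to a constant belonging to $U$. So for large $\rho$ it maps $D$ into the interior of one of the $\Delta_i$. Let $\Omega$ be the complement to these lines in $(D-V')\times(D-V'')$. The points $0,1,S'(u),A(w)$ define a map from $\Omega$ to a configuration space. On the diagonal $w=u$ it gives the monodromy of $S$. On a slice $w={\rm const}$ it gives the monodromy of an arrangement in which $A$ is horizontal. By a), for all but finitely many $w\in D-V''$ the points $\lambda_{sa}(w)$ are distinct and lie outside $V'$. Call such $w$ good. Lemma \ref{horizontal} applies to the good slices.

Let $O=D-V'-\bigcup{\rm int}\,\Delta_i$, and fix a good point $o\in O$. Let $\gamma$ be a path in $O$ through good points, from $o$ to a point $q\in\partial\Delta_i$. Take all meridians of the lines $\lambda_{sa}$, $s\in T$, in the punctured disc $\Omega\cap(\Delta_i\times\{o\})$, based at $(q,o)$. Carry them to $(o,o)$ along $\gamma\times\{o\}$. They generate a subgroup $N_T(\gamma)$ of $\pi_1(\Omega,(o,o))$.

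We claim that the same subgroup is obtained from the diagonal disc over $\Delta_i$ and the diagonal path over $\gamma$. Indeed, this path is homotopic in $O\times(D-V'')\subset\Omega$ to $\gamma\times\{o\}$ followed by $\{q\}\times\gamma$. Along the latter path the punctured discs $\Delta_i\times\{w\}$ move by an isotopy, ending at $w=q$. We continue the isotopy through the discs
$$w=q+t(u-q),\qquad u\in\Delta_i,$$
all of which contain $(q,q)$. Here $t$ goes from $0$ to $1$ along a path close to the real segment. Each line $\lambda_{sa}$ lying over $\Delta_i$ meets each of these discs at one interior point. Two punctures can coincide only for finitely many $t$, which we avoid. The last disc is the diagonal one, and the claim follows.

Let $N_T$ be generated by all $N_T(\gamma)$. Since each $\Delta_i$ contains at most one point of $V'$, the image of the fundamental group of the slice $w=o$ is generated by $N_{S'}$ and $\pi_1(O)$. The latter normalizes both $N_T$ and $N_{S'}$. Therefore the normal closure of the $T$-meridians of the slice maps onto the subgroup generated by the $N_{S'}$-conjugates of $N_T$. By the claim, these conjugates come from elements of $\Phi(A,T)$ on the diagonal. By Lemma \ref{horizontal}, their braids generate $\KK(A,T)$.

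\section{Layers.}

\subsection{Definition.}
Let $X\subset\C^n$ be a configuration space with a rational base point $b$. A vector $m\in\C^n$ defines the motion $u\mapsto bu+m$. It lies in $X$ for $u$ outside a finite set $V(m)$, and defines a homomorphism
$$\mu_m:\Phi(V(m))\to\pi_1(X,b).$$
Here $bu_0+m$ is joined to $bu_0$, and then to $b$, by segments. We also write $\mu_m$ for the composition with $\Phi(V)\to\Phi(V(m))$ whenever $V\supset V(m)$.

Let $W\subset\C^n$ be a rational linear subspace containing $b$ and the translations of the individual blocks. Then no two coordinates are proportional on $W$. Let $H_W$ be the image of $\pi_1(W\cap X)$ in $\pi_1(X)$.

Choose a {\it source} $m\in\C^n$ and a {\it target} $p\in W$. We change $m$ into $p$ one coordinate at a time, putting
$$m^{(i)}=(p_1,\dots,p_i,m_{i+1},\dots,m_n),\qquad c_i=p_i-m_i.$$
The {\it $i$-th step} consists of the lines
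$$h=s_{il}(u)=\frac{(b_l-b_i)u+m^{(i-1)}_l-m_i}{c_i},\eqno(2.1.1)$$
where $l\ne i$ runs through the block of $i$. Up to a translation and the factor $c_i$, the configurations $(0,(s_{il})_l)$ and $(1,(s_{il})_l)$ are this block of the motions $m^{(i-1)}$ and $m^{(i)}$ respectively.

The union of the steps is a {\it layer of type $0$}. Its image under $h\mapsto1-h$ is a {\it layer of type $1$}. A layer is {\it diagonal} if $X=X'\times X'$, $b=(b',b')$, and $W$ is spanned by the diagonal and the translations of the blocks. In this case $H_W$ is the diagonal subgroup.

Each line $s$ of a layer can be written as
$$h=h_s+\kappa_s(u-\pi_s)/c_s,\eqno(2.1.2)$$
where $\kappa_s=\pm(b_l-b_i)$ and $c_s=c_i$. We call $(\pi_s,h_s)$ the {\it pivot} of $s$. For a layer of type $\epsilon$ it is
$$\Bigl(-\frac{m_l-m_i}{b_l-b_i},\ \epsilon\Bigr)\ \ (l>i),\qquad
\Bigl(-\frac{p_l-p_i}{b_l-b_i},\ 1-\epsilon\Bigr)\ \ (l<i).\eqno(2.1.3)$$
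Adding a constant to all coordinates of $p$ adds this constant to each $c_s$ and leaves the pivots unchanged. We refer to this as translating the target.

\subsection{A system of layers.}
Let $X=\prod_{j=1}^k(X_j\times X_j)$, where the $X_j$ are configuration spaces and the two components of $b$ in each $X_j\times X_j$ are equal. Let $W$ be as in 2.1. Take two vectors $m'$ and $m=(m_{[1]},\dots,m_{[k]})$ in the ambient space of $X$, and form the following layers:

\smallskip
$L'$, of type $1$, with subspace $W$ and source $m'$;

$L''$, of type $0$, diagonal in $X\times X$, with source $(m',m)$;

$L_j$ $(1\le j\le k)$, of type $1$, diagonal in $X_j\times X_j$, with source $m_{[j]}$.
\smallskip

\noindent We call $L_0=L'\cup L''$ the {\it core}. The vectors $m,m'$ and the $k+2$ targets are independent parameters, which we take generic. For a union $L$ of layers we write $V_L=V(L\cup\{x,y\})$. Let $S=L_0\cup\dots\cup L_k$ and $\Phi=\Phi(V_S)$.

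\begin{lem}\label{generic}
a) The lines of $S$ have distinct non-zero slopes.

b) Any two different layers form a generic pair in $S\cup\{x,y\}$.

c) The sets $V_{L'},V_{L_1},\dots,V_{L_k}$ are disjoint. They meet $V_{L''}$ in $V(m')$, $V(m_{[1]}),\dots,V(m_{[k]})$ respectively.
\end{lem}
\Proof Within a step the constants $\kappa_s$ are distinct. The linear forms $c_s$ of different steps, in the same layer or not, are not proportional. This gives a).

The lines $s,s'$ meet at
$$u=\frac{\kappa_s\pi_sc_{s'}-\kappa_{s'}\pi_{s'}c_s+(h_{s'}-h_s)c_sc_{s'}}{\kappa_sc_{s'}-\kappa_{s'}c_s}.\eqno(2.2.1)$$
Suppose that they belong to different layers. By (2.1.3) their pivots differ, since layers which share part of a source have different types. Translating the two targets, we can make the lines parallel and distinct. So the denominator in (2.2.1) is the polar divisor of $u$ as a function of the parameters. In particular $u$ depends on two targets, and does not belong to $V_L$ for any single layer $L$.

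Suppose that a pair $s_1,s_1'$ gives the same function. The two denominators are proportional. Hence, after a possible interchange, $s_1$ is in the step of $s$ and $s_1'$ is in the step of $s'$. Setting $c_s=0$ gives $\pi_s=\pi_{s_1}$. This then holds identically, since $c_s=0$ can be achieved by translating the target. Likewise $\pi_{s'}=\pi_{s_1'}$. One of the two layers, say that of $s$, is diagonal. In a diagonal layer the $\pi_s$ within a step are distinct, so $s=s_1$. Proportionality of the denominators now gives $\kappa_{s'}=\kappa_{s_1'}$, i.e.\ $s'=s_1'$. This proves b).

For c) it suffices to show that a point of $V_L$ which does not depend on the target of the layer $L$ is a collision time of its source. An intersection with $x$ or $y$, or within a step, is a collision time of some $m^{(i)}$, and for these the assertion is clear. For $s,s'$ in different steps of $L$, translate the target until $c_s=0$. We obtain $u=\pi_s$, and the assertion follows from (2.1.3).

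\begin{lem}\label{mixed}
Let $A$ be a layer of type $1$, let $S'$ be a union of other layers, and let $T\subset S'$. For the lines $A\cup S'\cup\{x,y\}$ the map $\Phi(A,T)\to\KK(A,T)$ is onto.
\end{lem}
\Proof The braid monodromy is locally constant on a non-empty Zariski open set of parameters, which is connected. So it is enough to consider one point of this set. Start with generic parameters, replace the target $p$ of $A$ by $\rho p$, and let $\rho\to\infty$. The lines of $A$ tend to horizontal lines of heights $1$ and $1-p_l/p_i$. The latter heights differ from $0$ and $1$.

We verify condition b) of Proposition \ref{slow}. The finite limits of the points of $V_A$ depend only on the source and target of $A$. Consider the abscissa at which a line $s$ of another layer $B$ meets a limit line. If the pivot of $s$ is not on the limit line, this abscissa varies when the target of $B$ is translated. Otherwise $h_s=1$ and the abscissa is $\pi_s$. By (2.1.3) it then varies with the target of $B$ if $B=L''$, and with the source of $B$ if $B$ has type $1$. In every case it varies with a parameter on which $A$ does not depend. So condition b) holds for generic parameters. Condition a) holds by Lemma \ref{generic}.

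\subsection{The braids detected by a layer.}
Take $u_0$ so large that the lines of $S$ avoid the disc $|h|\le2$ for $u\ge u_0$. Let $L$ be a union of layers. We call a loop {\it exterior on $L$} if its braid on $L\cup\{x,y\}$ can be represented with $x,y$ fixed and with the points of $L$ staying outside this disc. We call it {\it neutral on $L$} if it fixes the homotopy class of the segment $[0,1]$ in $\C-L(u_0)$. Each condition defines a subgroup, and an exterior loop is neutral.

Exterior braids on two disjoint sets $A$ and $T$ extend to an exterior braid on $A\cup T$. Two braids with the same restrictions differ by an element of $\KK(A,T)$. So Lemma \ref{mixed} yields the following.

\begin{coro}\label{correct}
Let $A$ be a layer of type $1$ and $T$ a union of other layers. If $\beta\in\Phi$ is exterior on $A$ and on $T$, then $\beta\nu$ is exterior on $A\cup T$ for some $\nu\in\Phi(A,T)$.
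\end{coro}

\begin{lem}\label{layer}
Let $L$ be a layer with subspace $W$, generic source $m$ and generic target $p$.

a) If $\beta\in\Phi(V_L)$ is neutral on $L$, then $\mu_m(\beta)\in H_W$.

b) Every element of $H_W$ is $\mu_m(\beta)$ for some $\beta$ exterior on $L$.

c) Suppose that $L$ is diagonal and $m=(m^1,m^2)$. Let $\beta^i\in\Phi(V(m^i))$ satisfy $\mu_{m^1}(\beta^1)=\mu_{m^2}(\beta^2)$. Then some element of $\Phi(V_L)$, exterior on $L$, maps to both $\beta^1$ and $\beta^2$.
\end{lem}
\Proof We may assume that $L$ has type $0$.

a) Lemma \ref{path}, applied to the $i$-th step, shows that $\mu_{m^{(i-1)}}(\beta)=\mu_{m^{(i)}}(\beta)$. Hence $\mu_m(\beta)=\mu_p(\beta)\in H_W$.

b) Put $d=m-p$. The $i$-th motion is $e+(m^{(i)}-p)$, where $e=bu+p$. Both $m^{(i)}-p$ and $c_i$ depend only on $d$. Letting $e$ range over $W$, we extend the functions (2.1.1) to affine functions on $W$ which depend only on $d$. Let $W^0\subset W$ be the set where they are distinct and different from $0$ and $1$. The monodromy of $L$ factors through
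$$\Phi(V_L)\to\pi_1(W^0).\eqno(2.3.1)$$
The slopes are distinct and non-zero, so no removed hyperplane is parallel to $b$. Also $p$ is generic for fixed $d$. Thus the line $bu+p$ is generic, and (2.3.1) is onto.

Represent an element of $H_W$ by a loop $\gamma$ in $W$ which avoids the linear parts of all the removed hyperplanes. For large $\rho$ the loop $p+\rho\gamma$ lies in $W^0$, and on it all $|s_{il}|>2$. A preimage of this loop under (2.3.1) is the required $\beta$.

c) By b) and symmetry, it is enough to treat the case $\beta^1\in\Ker\mu_{m^1}$, $\beta^2=1$. We shall find the required element in the kernel of (2.3.1). Let $\mathcal B^1,\mathcal B^2$ be the arrangements in $W$ on which $e+d$ has a collision in the first, respectively second, factor. Let $W^1$ be the complement to their union. Since $d$ is generic, in a generic plane through the line $bu+p$ the lines of $\mathcal B^1$ meet those of $\mathcal B^2$ only in nodes.

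Present $\pi_1(W^1)$ as a quotient of $\Phi(V(m))$ by van Kampen's relators. The relators at the multiple points of $\mathcal B^1$ become trivial in $\Phi(V(m^2))$. All the other relators become trivial in $\Phi(V(m^1))$. So the former normally generate $\Ker\mu_{m^1}$ in $\Phi(V(m^1))$. Thus some element of $\Ker(\Phi(V(m))\to\pi_1(W^1))$ maps to $(\beta^1,1)$. Lift it to $\Phi(V_L)$. Its image in $\pi_1(W^0)$ lies in the normal closure of the meridians of the remaining hyperplanes. Since (2.3.1) is onto, this image can be cancelled by a product of conjugates of loops around $V_L-V(m)$.

\medskip
We return to the system of 2.2. Put $\mu=\mu_m$, and let $\Sigma\subset\Phi$ be the group of loops exterior on the core. Applying Lemma \ref{layer} a) to $L'$ and $L''$, we obtain
$$\mu(\beta)\in H_W\quad\text{if $\beta$ is neutral on }L_0.\eqno(2.3.2)$$

\begin{lem}\label{glue}
Let $\beta_j\in\Phi(V_{L_j})$ be such that $(\mu_{m_{[j]}}(\beta_j))_j\in H_W$. Then there is an element of $\Sigma$ which maps to every $\beta_j$. In particular $\mu(\Sigma)=H_W$.
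\end{lem}
\Proof Choose an element of $\Phi(V(m))$ which agrees with each $\beta_j$ in $\Phi(V(m_{[j]}))$. By Lemma \ref{layer} b), there is an exterior element of $\Phi(V_{L'})$ having the same image in $\pi_1(X)$. By c), there is an exterior element of $\Phi(V_{L''})$ compatible with both. For any finite sets $V,V'$ the map
$$\Phi(V\cup V')\to\Phi(V)\times_{\Phi(V\cap V')}\Phi(V')$$
is onto. So by Lemma \ref{generic} c) all these elements have a common lift to $\Phi$. Correct it by an element of $\Phi(L',L'')$ as in Corollary \ref{correct}. This does not change its images in the $\Phi(V_{L_j})$.

\section{Modules in arrangement groups.}

\subsection{Statement of the theorem.}
Let $Y$ be a rational arrangement complement with a rational base point, and let $G=\pi_1(Y)$. A {\it linear equalizer} is a subgroup
$$E=\{g\in G\mid f_*(g)=f'_*(g)\},$$
where $f,f'$ are rational affine maps from $Y$ to the same configuration space which agree at the base point. A finite intersection of linear equalizers is again one.

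For a $G$-set $\Lambda$ let $I(\Lambda)$ be the kernel of the augmentation $\Z[\Lambda]\to\Z$. For any subgroups $E_1,\dots,E_k$ put
$$\CC(E_1,\dots,E_k)=\Coker\Bigl(I(G)\to\bigoplus_jI(G/E_j)\Bigr).\eqno(3.1.1)$$

\begin{theo}\label{embedding}
Let $E_1,\dots,E_k$ be linear equalizers. Let $F$ be a finitely generated free group and $F\to G$ a homomorphism. Then $\CC(E_1,\dots,E_k)\rtimes F$ embeds in the group of a rational line arrangement.
\end{theo}

\subsection{Proof of the theorem.}
{\it Step 1. Passage to a linear subspace.} Let $f_j,f_j':Y\to X_j$ define $E_j$. We may include among these a pair in which both maps are the constant $(0,1)\in\Conf_2$, since its equalizer $G$ contributes nothing to (3.1.1). Let $f=(f_j,f'_j)_j:Y\to X=\prod(X_j\times X_j)$. Let $b$ be the image of the base point, and let $W$ be spanned by $f(Y)$ and the translations of the blocks.

Modulo these translations, $W\cap X$ is the product of $\C^*$ and the part of $X$ lying in the affine span of $f(Y)$. The group $G$ maps onto the fundamental group of this second factor. Hence $H=H_W$ is generated by $f_*(G)$ and the central loop $e^{2\pi it}b$. Let $H_j\subset H$ consist of the elements whose two components in $\pi_1(X_j)$ agree. It contains the central loop, and its preimage in $G$ is $E_j$. So $G/E_j=H/H_j$, and the module (3.1.1) equals $\CC=\CC(H_1,\dots,H_k)$.

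\smallskip
{\it Step 2. The arrangement.} Form the system of layers of 2.2 with generic rational parameters. Let $\Gamma$ be the group of the projective arrangement consisting of $x$, $y$, $S$ and the vertical lines over
$$V_0=V_S-\bigcup_{1\le i<j\le k}V(L_i,L_j).$$
The line at infinity does not belong to the arrangement. The intersection points over $\PP^1-V_0$ are the nodes $L_i\cap L_j$ with $1\le i<j$, and the node $x\cap y$ at infinity.

Choose a basis of meridians for $\Pi=\Pi(S\cup\{x,y\})$. Take for the meridians $x,y$ loops in the disc $|h|\le2$ joined to the base point by a common path, and put $r=[x,y]$. Let $\Pi_0$ be generated by $x,y$ and the meridians of $L_0$, and let $\Pi_j$ be generated by $\Pi_0$ and the meridians of $L_j$. These groups are also quotients of $\Pi$, and as quotients they carry actions of $\Phi$. Put $K_j=\Ker(\Pi_j\to\Pi_0)$. Making the subgroups $R_{L_1},\dots,R_{L_k}$ commute with each other turns $\Pi$ into
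$$N_0=K\rtimes\Pi_0,\qquad K=K_1\times\dots\times K_k.$$

Let $N$ be the group (1.3.1). For $1\le i<j$ the group $\Phi(L_i,L_j)$ acts trivially on $N$. By Lemma \ref{mixed} and Corollary \ref{commute}, $N$ is therefore a quotient of $N_0$. Conversely, the relations of the nodes $L_i\cap L_j$ already hold in $N_0$. Hence
$$N=N_0/\langle\!\langle\,\beta(r)\mid\beta\in\Phi\,\rangle\!\rangle.\eqno(3.2.1)$$

\smallskip
{\it Step 3. Cocycles.} An element $\beta\in\Sigma$, acting on the quotient $\Pi_0$, conjugates $x$ and $y$ by the same element $g_\beta\in\Pi_0$. This element is unique. Define an automorphism of $N_0$ by $\tilde\beta(z)=g_\beta^{-1}\beta(z)g_\beta$. It preserves each $K_j$ and descends to $N$. We have
$$\tilde\beta(r)=k(\beta)\,r,\qquad k(\beta)=k_1(\beta)\cdots k_k(\beta),\quad k_j(\beta)\in K_j.$$
Let $\eta_j(\beta)$ be the image of $k_j(\beta)$ in $N$. By (3.2.1) the product of the $\eta_j(\beta)$ is trivial. So $\eta_j(\beta)$ lies both in the image of $K_j$ and in that of $\prod_{i\ne j}K_i$. Therefore it belongs to the center $\mathcal Z$ of the image of $K$. In additive notation,
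$$\eta_1(\beta)+\dots+\eta_k(\beta)=0.\eqno(3.2.2)$$

Since $g_{\beta\beta'}\equiv\beta(g_{\beta'})g_\beta$ modulo $K$, the automorphism $\widetilde{\beta\beta'}$ is $\tilde\beta\tilde\beta'$ followed by conjugation by some $c\in K$. Thus $\Sigma$ acts on $\mathcal Z$, and
$$k(\beta\beta')=c\,\tilde\beta(k(\beta'))\,k(\beta)\,(rc^{-1}r^{-1}).$$
Taking the $j$-th components and passing to $N$, where $r=1$, we obtain
$$\eta_j(\beta\beta')=\beta\cdot\eta_j(\beta')+\eta_j(\beta).\eqno(3.2.3)$$

\smallskip
{\it Step 4. A vanishing result.} We claim that
$$\eta_j(\beta)=0\quad\text{if }\beta\in\Sigma,\ \mu(\beta)\in H_j.\eqno(3.2.4)$$
Suppose first that $\beta$ is exterior on $L_0\cup L_j$. Then in $\Pi_j$ it conjugates $x$ and $y$ by a common element lying over $g_\beta$. So $k_j(\beta)=crc^{-1}r^{-1}$ for some $c\in K_j$, and $\eta_j(\beta)=0$.

Next suppose that $\beta\in\Sigma$ is exterior on $L_j$. By Corollary \ref{correct} there is $\nu\in\Phi(L_j,L_0)$ such that $\beta\nu$ is exterior on $L_0\cup L_j$. For $i\ne j$ the braid of $\nu$ on $L_0\cup L_i\cup\{x,y\}$ is trivial, so $\eta_i(\nu)=0$. By (3.2.2) also $\eta_j(\nu)=0$. Hence $\eta_j(\beta)=\eta_j(\beta\nu)=0$.

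Finally let $\beta$ be as in (3.2.4). By Lemmas \ref{layer} b) and \ref{glue}, there is $\beta'\in\Sigma$ which is exterior on $L_j$ and has the same image as $\beta$ in $\Phi(V_{L_i})$ for all $i\ne j$. The previous case gives $\eta_j(\beta')=0$, and $\eta_i(\beta'^{-1}\beta)=0$ for $i\ne j$. Now (3.2.4) follows from (3.2.2) and (3.2.3).

Since $\mu(\Sigma)=H$, formulas (3.2.2)--(3.2.4) show that there is a $\Sigma$-equivariant homomorphism
$$\lambda:\CC\to\mathcal Z,\qquad[\mu(\beta)H_j]-[H_j]\mapsto\eta_j(\beta).$$

\smallskip
{\it Step 5. Injectivity of $\lambda$.} Let $\Lambda_j=\Pi(L_0\cup L_j)$ and $B_j=\Ker(\Pi_j\to\Lambda_j)$. The group $B_j$ is free on the elements $x_g=gxg^{-1}$ and $y_g=gyg^{-1}$, $g\in\Lambda_j$. The quotient $[B_j,B_j]/[[B_j,B_j],B_j]$ is the exterior square of its abelianization. So there is a homomorphism
$$\psi_j:[B_j,B_j]\to\Z[\Lambda_j]$$
taking $[x_g,y_{g'}]$ to $g^{-1}g'$, and taking $[x_g,x_{g'}]$ and $[y_g,y_{g'}]$ to zero. It is invariant under conjugation by $\Pi_j$.

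For $\beta\in\Phi$, the value $\psi_j(\beta(r))$ is a single element $a_j(\beta)\in\Lambda_j$. It is the class of the segment $[0,1]$ transported by $\beta$, where paths from $0$ to $1$ are closed up by the tails of $x$ and $y$. In particular $a_j(\beta)=a_j(\beta')$ if and only if $\beta^{-1}\beta'$ is neutral on $L_0\cup L_j$.

Define an additive map $\theta_j:\Z[\Lambda_j]\to\CC$ as follows. If $\beta$ is neutral on $L_0$, put
$$\theta_j(a_j(\beta))=[\mu(\beta)H_j]-[H_j],$$
which makes sense by (2.3.2). On the remaining elements of $\Lambda_j$ put $\theta_j=0$. This is well defined, because a loop neutral on both $L_0$ and $L_j$ is mapped by $\mu$ into $H_j$, by Lemma \ref{layer} a).

Let ${\rm pr}_j:N_0\to\Pi_j$ be the projections. Let $N_1\subset N_0$ be the normal subgroup of elements $z$ with ${\rm pr}_j(z)\in[B_j,B_j]$ for all $j$. The homomorphism
$$\chi=\sum_j\theta_j\circ\psi_j\circ{\rm pr}_j:N_1\to\CC$$
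is invariant under conjugation by $N_0$. It vanishes on every $\beta(r)$. Indeed, if $\beta$ is not neutral on $L_0$ then each summand is zero, and otherwise the sum is a defining relation of $\CC$. By (3.2.1), $\chi$ descends to the image of $N_1$ in $N$.

For $\beta\in\Sigma$, the $j$-th projection of $k_j(\beta)$ is that of $\tilde\beta(r)r^{-1}$, and its other projections are trivial. Hence $\chi(\eta_j(\beta))=[\mu(\beta)H_j]-[H_j]$, i.e.\ $\chi\circ\lambda$ is the identity.

\smallskip
{\it Step 6. End of the proof.} For each free generator of $F$, lift its image in $H$ to an element $\beta\in\Sigma$. By 1.3 there is an element of $\Gamma$ which acts on $N$ as $\tilde\beta$. These choices define a homomorphism $\sigma:F\to\Gamma$, and
$$(c,g)\mapsto(\lambda(c)\sigma(g),\,g)$$
is an embedding of $\CC\rtimes F$ in $\Gamma\times F$. By 1.1 the latter is the group of a rational line arrangement.

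\section{Realization of finitely presented modules.}

In this section we show that the modules (3.1.1) contain all finitely presented modules over a product of two free groups, regarded as modules over the first factor.

\subsection{Subgroups generated by linear equalizers.}
Put $\widehat\CC(E_1,\dots,E_k)=\Coker(\Z[G]\to\bigoplus_j\Z[G/E_j])$. It contains $\CC(E_1,\dots,E_k)$ as the subgroup generated by the differences $[gE_j]-[g'E_j]$.

\begin{lem}\label{join}
Let each of $J_1,J_2,J_3\subset G$ be generated by finitely many linear equalizers. Then $\widehat\CC(J_1,J_2,J_3)$ embeds as a $G$-module in a module (3.1.1) formed from linear equalizers for $Y\times(\C^*)^n$, for some $n$.
\end{lem}
\Proof Take a graph consisting of three directed paths, each of length at least two, with a common initial vertex and a common terminal vertex. Label the edges $e$ of the $a$-th path by linear equalizers $E_e$ which together generate $J_a$. Introduce a factor $\C^*$ for each vertex $v$, and write the elements of the new fundamental group as $(g,(n_v))$.

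For an edge $e$ from $v$ to $v'$ let $\tilde E_e=\{(g,n)\mid g\in E_e,\ n_v=n_{v'}\}$. This is a linear equalizer. Its cosets are indexed by $gE_e$ and $n_{v'}-n_v$. So $\widehat\CC((\tilde E_e)_e)$ has generators $[g,l]_e$, depending on $gE_e$ and $l\in\Z$, and relations
$$\sum_e[g,n_{v'}-n_v]_e=0.\eqno(4.1.1)$$
Only one edge joins two given adjacent vertices $v,v'$. Taking the mixed difference of (4.1.1) in $n_v$ and $n_{v'}$, we see that $d_e(g)=[g,l+1]_e-[g,l]_e$ does not depend on $l$. Taking the difference at an interior vertex of a path, we see that $d_e(g)$ is the same for all edges of the $a$-th path. Its value $d_a(g)$ therefore depends only on $gJ_a$. The difference at the terminal vertex gives $d_1(g)+d_2(g)+d_3(g)=0$.

Thus $[gJ_a]\mapsto d_a(g)$ defines a $G$-map $\widehat\CC(J_1,J_2,J_3)\to\CC((\tilde E_e)_e)$. It has a left inverse, given by $[g,l]_e\mapsto l[gJ_a]$ for $e$ in the $a$-th path. This assignment respects (4.1.1), because the sums along the paths telescope.

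\subsection{Labels of meridians.}
Let $Z\subset\Q$ be a finite set with at least two elements, and let $C=\C-Z$. An {\it edge} will now mean a pair $e=(z,z')$ of distinct rational points of $C$. Put $S_e=(Z-z)/(z'-z)$. The triple $(\C-S_e,0,1)$ is identified with $(C,z,z')$ by an affine map.

Consider finitely many edges for which the sets $S_e$ are disjoint. Let $X$ be the space of configurations of distinct points $p,q,(S_e)_e$, based at $(0,1,(S_e)_e)$. Let $\bar X$ be the space in which $p=q$ is also allowed. Put
$$P=\pi_1(X),\quad R=\Ker(P\to\pi_1(\bar X)),\quad K=\Ker\Bigl(P\to\prod_e\pi_1(Q_{|Z|})\Bigr).$$
Here the $e$-th map retains $p$, $q$ and $S_e$. Note that $R\subset K$. Let $\Lambda$ be the product, over the edges $(z,z')$, of the sets of homotopy classes of paths from $z$ to $z'$ in $C$. By 1.2, the group $P/K$ acts on $\Lambda$.

A path in $\bar X$ from the base point to the divisor $p=q$ has a {\it label} in $\Lambda$. It is obtained by transporting the constant path from $p$ to $q$ back to the base point, in each $\C-S_e$. Every label occurs, since $\pi_1(\C-\bigcup S_e)$ maps onto $\prod\pi_1(\C-S_e)$.

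\begin{lem}\label{label}
There is a $P$-equivariant isomorphism $R/[R,K]\cong\Z[\Lambda]$ which takes a meridian of $p=q$ to the label of its tail. Meridians with equal labels are conjugate by $K$.
\end{lem}
\Proof A loop in $R$ bounds a disc in $\bar X$ transversal to the divisor. Add the labels of the intersection points, with signs. The coefficient of a given label is an intersection number, in the universal cover of $\bar X$, with a union of components of the preimage of the divisor. Since $\pi_2(\bar X)=0$, it does not depend on the disc. We obtain an equivariant surjection $R\to\Z[\Lambda]$, which kills $[R,K]$.

Take two meridians with equal labels. Since the divisor is connected, we can assume that their tails have the same end point. Together the tails form a loop at this point. By Lemma \ref{path}, its image in each $\pi_1(Q_{|Z|})$ is diagonal. The fundamental group of the divisor maps onto the product of these diagonals, because the sets $S_e$ can be moved one at a time. Prolong one tail by a suitable loop in the divisor; this does not change its meridian. The two tails then differ by an element of $K$. Since $R$ is generated by meridians, the lemma follows.

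\subsection{The construction.}

\begin{theo}\label{module}
Let $F$ be a free group of finite rank at least two, and let $\MM$ be a finitely presented left $\Z[F\times F]$-module. Let $F$ act on $\MM$ through the first factor. Then $\MM\rtimes F$ embeds in the group of a rational line arrangement.
\end{theo}

\Proof {\it Step 1. Presentations.} Auxiliary generators with relations $e+e'=0$ provide any number of copies of a generator and of its negative. So we can present $\MM$ in such a way that every generator occurs in a relation and every relation has the form
$$\sum_{i\in I_r}w_{ri}e_i=0,\qquad w_{ri}\in F\times F,\eqno(4.3.1)$$
with distinct generators $e_i$. Two copies of this presentation, with generators $e_i$ and $e_i'$, present $\MM\oplus\MM$. Let $\RR_1,\RR_2,\RR_3$ be the sets of relations obtained by adding to it all $e'_i=0$, all $e_i=0$, and all $e_i+e_i'=0$ respectively. Each of them presents $\MM$, and the corresponding maps $\MM\oplus\MM\to\MM$ are
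$$(m,m')\mapsto m,\qquad(m,m')\mapsto m',\qquad(m,m')\mapsto m-m'.\eqno(4.3.2)$$
From now on $I$ indexes the generators of both copies, and (4.3.1) describes all the relations $r\in\RR=\RR_1\cup\RR_2\cup\RR_3$.

\smallskip
{\it Step 2. Generators.} Take $Z$ such that $\pi_1(C)=F$. Choose generic rational points $z_a^\nu\in C$ for $\nu=1,2$ and $a\in\{0\}\sqcup I\sqcup\RR$. Join them to the base point $z_0^1$. This identifies the classes of paths between any two of them with $F$, compatibly with composition.

For $i\in I$ apply 4.2 to the following edges:
$$(z_0^\nu,z_i^\nu)\quad\text{and}\quad(z_r^\nu,z_l^\nu)\qquad(\nu=1,2;\ r\in\RR;\ l\in I_r).$$
Denote the resulting objects by $X_i,P_i,R_i,K_i,\Lambda_i$. A label in $\Lambda_i$ is a pair $(g,\omega)$, where $g\in F\times F$ and $\omega=(\omega_{rl})$ is an array of elements of $F\times F$. Thus
$$\VV=\bigoplus_i\Z[\Lambda_i]=\bigoplus_\omega\VV_\omega,$$
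where each $\VV_\omega$ is a free $\Z[F\times F]$-module on the $e_i$.

\smallskip
{\it Step 3. Relations.} Fix $r\in\RR$. To each edge assign a pair $(z_*,c)$ of rational numbers. For each $\nu$, we require that the edges $(z_0^\nu,z_i^\nu)$ and $(z_r^\nu,z_i^\nu)$, $i\in I_r$, all receive the same pair. Apart from this the pairs are generic. For $i\in I_r$ define an affine map $\xi_{ri}$ of the $v$-line by $p=0$, $q=1-v$ and
$$S_e(v)=\frac{(Z-z_*)(1-cv)-(z-z_*)(1-v)}{z'-z},\qquad e=(z,z').$$
It takes $0$ to the base point of $X_i$. At $v=1$ it crosses the divisor $p=q$ of $\bar X_i$ transversally. Let $B\subset\Q$ be the finite set of $v\ne1$ at which some $\xi_{ri}$, for some $r$, leaves $X_i$.

The affine map taking $S_e(v)$ to $Z$ takes $p$ and $q$ to $z(v)$ and $z'(v)$, where
$$z(v)=z_*+(z-z_*)\frac{1-v}{1-cv}.\eqno(4.3.3)$$
So a path from $0$ to $1$ in $\C-B$ gives paths $\gamma_z,\gamma_{z'}$ in $C$ from $z,z'$ to $z_*$. The label of its image at the edge $e$ is $\gamma_z\gamma_{z'}^{-1}$.

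The paths belonging to the different maps (4.3.3) can be prescribed independently. Indeed, each of these maps is a M\"obius transformation, and so is surjective on $\pi_1$. The preimages of $Z$ under the different maps are disjoint from each other and from the poles. Hence the image of $\pi_1(\C-B)$ in the product of the groups $\pi_1(C)$ contains normal generators of each factor, and is the whole product.

Consequently, for a meridian $\tau$ of the point $1$, the meridians $\xi_{ri*}(\tau)$ have labels
$$(g\,\omega_{ri},\ \omega),\qquad i\in I_r,\eqno(4.3.4)$$
where $(g,\omega)$ does not depend on $i$ and can be arbitrary. Here $g$ has the components $\gamma_{z_0^\nu}\gamma_{z_r^\nu}^{-1}$.

\smallskip
{\it Step 4. The subgroups.} Let
$$Y=(\C-B-\{1\})\times C\times\prod_i(X_i\times X_i),\qquad G=\Psi\times F\times\prod_i(P_i\times P_i),$$
where $\Psi=\pi_1(\C-B-\{1\},0)$. We define subgroups $T$ and $D_r$ of $G$.

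The group $T$ consists of the elements $(\tau,\gamma,(g_i,g_i)_i)$ satisfying the following condition for every $i$. The image of $g_i$ in $\pi_1(Q_{|Z|})$ is $(\gamma,1)$ at the edge $(z_0^1,z_i^1)$, and is trivial at all other edges.

The group $D_r$ consists of the elements $(\tau,1,(g_i,1)_i)$ such that $\tau$ is trivial in $\pi_1(\C-B)$, $g_i=\xi_{ri*}(\tau)$ for $i\in I_r$, and $g_i=1$ for $i\notin I_r$.

Each of these conditions is an equality of braids induced by two affine maps, one of them possibly constant. For the conditions on $\tau$ and $\gamma$ we use the $\pi_1$-injective maps $v\mapsto(v,B)$ and $z\mapsto(z,Z)$. So $T$ and the $D_r$ are linear equalizers. Put
$$J_a=\langle T,\ D_r\ (r\in\RR_a)\rangle,\qquad a=1,2,3.$$

Let $R=\prod_i(R_i\times1)$. It is normal in $G$ and meets $T$ trivially. By Lemma \ref{label} it maps onto $\VV$, with kernel $\prod[R_i,K_i]$. The group $T$ contains $\Psi$ and the diagonal copy of each $K_i$. It maps onto $F$, as one sees by moving the point $p$. It acts on each $\VV_\omega$ by left multiplication by $(\gamma,1)$.

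Since $\Psi\subset T$, the group $J_a$ is the product of $T$ and the smallest $T$-invariant subgroup of $R$ which contains the projections of the $D_r$, $r\in\RR_a$. This subgroup contains $[R_i,K_i]$ for every $i$. Indeed, choose $r\in\RR_a$ with $i\in I_r$. Commutators with the diagonal copy of $K_i$ give the elements $[\xi_{ri*}(\tau),g]$, $g\in K_i$, and their $K_i$-conjugates. By (4.3.4) and Lemma \ref{label}, every meridian in $R_i$ is $K_i$-conjugate to some $\xi_{ri*}(\tau)$. As $R_i\subset K_i$, these elements generate $[R_i,K_i]$.

It now follows from (4.3.4) that
$$RT/J_a=\VV/U_a,\qquad U_a=\bigoplus_\omega U_{a,\omega},\eqno(4.3.5)$$
where $U_{a,\omega}\subset\VV_\omega$ is the submodule generated by the elements $\sum_{i\in I_r}\omega_{ri}e_i$, $r\in\RR_a$.

\smallskip
{\it Step 5. End of the proof.} The group $\widehat\CC(J_1,J_2,J_3)$ is a direct sum indexed by the cosets of $RT$ in $G$. By (4.3.5), the summand of the trivial coset has generators $[v]_a$, depending on $v\in\VV$ modulo $U_a$, and relations
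$$[v]_1+[v]_2+[v]_3=0.$$
For $\omega=w=(w_{ri})$ we have $\VV_w/U_{a,w}=\MM$. By (4.3.2), the relations with $v\in\VV_w$ read
$$[m]_1+[m']_2+[m-m']_3=0.$$
They show that $[m+m']_1-[m']_1$ does not depend on $m'$. Hence $m\mapsto[m]_1-[0]_1$ is additive, and it is clearly $T$-equivariant. To obtain a left inverse, project $\VV$ to $\VV_w$ and send $[m]_1,[m]_2,[m]_3$ to $m,-m,-m$ respectively.

Choose a section $F\to T$. We have embedded $\MM$ in $\widehat\CC(J_1,J_2,J_3)$ as an $F$-module. Lemma \ref{join} and Theorem \ref{embedding} complete the proof.

\section{Subgroups of arrangement groups.}

\subsection{Proof of the Main Theorem.}
A module is {\it recursively presented} if it has a finite or countable list of generators and a recursively enumerable set of defining relations. We shall use the following theorem of Belyaev ([B]): a finitely generated associative ring with a recursively enumerable set of defining relations embeds in a finitely presented associative ring. We do not assume that the embedding preserves the unit.

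\begin{lem}\label{cyclic}
Let $M$ be a recursively presented module over a finitely generated free group $F$. Then $M$ embeds $F$-equivariantly in a recursively presented cyclic module over $F'=F*\langle a,t\rangle$.
\end{lem}
\Proof Let $m_0,m_1,\dots$ be the generators of $M$. Adjoin to $\Z[F']\otimes_{\Z[F]}M$ a generator $e$ and the relations $(a-1)t^ne=m_n$. The elements $t^{-n}at^n$ freely generate a subgroup of $F'$. Hence the elements $(a-1)t^n$ freely generate a left ideal of $\Z[F']$. So the new module is a pushout along an injection, and it contains the induced module, which contains $M$.

\begin{prop}\label{recursive}
If $M$ is a recursively presented module over a finitely generated free group $F$, then $M\rtimes F$ embeds in the group of a rational line arrangement.
\end{prop}
\Proof By Lemma \ref{cyclic} we may assume that $M$ is cyclic. Let $F$ act trivially on the right of $M$, and form the ring $\Z[F]\oplus M$ with $M^2=0$. It is finitely generated and recursively presented. Embed it in a finitely presented ring and adjoin a unit, obtaining a ring $A$. Let $\varepsilon\in A$ be the image of the original unit. Then $\gamma\mapsto\gamma+1-\varepsilon$ maps $F$ to the units of $A$, and $M\subset A$ is a left $F$-submodule.

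The ring $\MM$ of $2\times2$ matrices over $A$ is finitely presented and is generated by finitely many elementary matrices. Embed $A$ in it diagonally. Adding free generators to $F$ for these elementary matrices, we obtain a free group $\tilde F\supset F$ and a surjection of rings $\Z[\tilde F]\to\MM$. Its kernel is finitely generated as a two-sided ideal. This means that $\MM$ is a finitely presented module over $\tilde F\times\tilde F$, acting by left and right multiplication. Since $M\rtimes F\subset\MM\rtimes\tilde F$, the proposition follows from Theorem \ref{module}.

\medskip
Let $F_2$ be the free group of rank two. Enumerate all recursive presentations of finitely generated $F_2$-modules, and let $M_u$ be the direct sum of the modules which they present. It is recursively presented. Let $\mathcal A$ be an arrangement whose group contains $M_u\rtimes F_2$. Every finitely generated free group embeds in $F_2$, and a module embeds in the induced module. Together with Lemma \ref{cyclic}, this shows that $\pi_1(\PP^2-\mathcal A)$ contains all the groups $M\rtimes F$ of Proposition \ref{recursive}.

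A finitely generated abelian-by-free group splits as $M\rtimes F$, with $F$ of finite rank and $M$ a finitely generated module. If the group is recursively presented, so is $M$. Conversely, every finitely generated subgroup of a finitely presented group is recursively presented. This proves a).

For b) it suffices to find a recursively presented module over $\mathcal O=\Z[t,t^{-1}]$ which contains all countable $\mathcal O$-modules. Let $M_0$ be the direct sum of countably many copies of $\mathcal O/(a_1,\dots,a_l)$ for every finite tuple $(a_i)$ in $\mathcal O$. Given $M_n$, consider every tuple $(a_i)$ and every tuple $(m_i)$ in $M_n$ which satisfies the linear relations holding among the $a_i$. For each such pair adjoin a generator $e$ with relations $a_ie=m_i$. This is a pushout along an injection, so the resulting module $M_{n+1}$ contains $M_n$. Generators for the relations among the $a_i$ can be computed by means of Gr\"obner bases over $\Z$ ([AL], ch.\ 4). Hence $M_\infty=\bigcup M_n$ is recursively presented.

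By Baer's criterion $M_\infty$ is injective. It therefore contains the direct sum, over all primes $\mathfrak p$, of countably many copies of the injective hull of $\mathcal O/\mathfrak p$. Every injective module over the Noetherian ring $\mathcal O$ is a direct sum of such hulls ([Ma]). For the injective hull of a countable module the number of summands is countable. This proves b).

\subsection{Examples.}
1. The group of $\mathcal A$ contains $BS(1,n)=\Z[1/n]\rtimes\Z$, the lamplighter groups $(\Z/n\Z)\wr\Z$, and the fundamental groups of all torus bundles over the circle. In particular it has solvable subgroups of exponential growth and distorted cyclic subgroups.

\noindent 2. It contains every countable abelian group. A divisible subgroup lies in every subgroup of finite index, so all subgroups of finite index contain $\Q$ and $\Q/\Z$. Thus the group is neither virtually torsion-free nor residually finite. By Malcev's theorem it is not linear over any field.

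\noindent 3. Apply Lemma \ref{cyclic} to the abelian group with generators $m_n$ and relations $m_n=0$ for $n$ in a recursively enumerable set which is not recursive. We obtain a finitely generated, recursively presented abelian-by-free group with unsolvable word problem. Hence the word problem for the group of $\mathcal A$ is unsolvable.

\end{document}
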